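\documentclass[11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\E{\mathbb E}\def\P{\mathbb P}
\def\cF{\mathcal F}\def\cW{\mathcal W}\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Dimers on the torus with random weights:\\ super-roughness of the instanton component}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the known scaling limits of dimers on Riemann surfaces, the change of height around a handle has fluctuations of order one. Physicists predict that independent random edge weights destroy this behaviour and lead to a super-rough phase. We prove this for the height change on the $L\times L$ honeycomb torus, when the edges in one of the three directions carry i.i.d.\ Gamma weights. For every strength of the disorder, and near every non-frozen magnetic field, the variance of the height change, averaged over the field, is at least $c\log L$. The proof rests on an exact formula for the law of the random spectral curve. It shows that the holes of the amoeba have locally independent exponential areas, and the logarithm is then that of the Ajtai--Koml\'os--Tusn\'ady matching theorem. We also show that there is no gaseous phase and that the Monge--Amp\`ere equation of periodic dimer models fails.
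\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and main result}

On a Riemann surface the height function of a dimer configuration is multivalued. Its periods form the \textbf{instanton component}. Berestycki, Laslier and Ray \cite{BLR1,BLR2} proved that, for a large class of Temperleyan graphs, the height fluctuations have a universal and conformally invariant limit. Their method needs no periodicity, and this raises the question of how far universality extends. The basic test is to choose the edge weights independently at random.

The answer predicted in physics is that universality breaks down, however weak the disorder. According to Cardy and Ostlund \cite{CO} and Toner and DiVincenzo \cite{TD}, the disorder at each scale acts on larger scales as an additional random tilt. The tilt felt at scale $L$ then has variance of order $\log L$, rather than of order one. This is the \textbf{super-rough phase}. In the plane it should give height differences of variance $\log^2L$. On the torus the instanton component is the response to the uniform part of the tilt, so its variance should be of order $\log L$. Our aim is to prove that it is at least that large in a model with i.i.d.\ weights.

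Let $G_L$ be the honeycomb lattice on the torus, with white vertices $\circ_v$ and black vertices $\bullet_v$ for $v\in(\Z/L\Z)^2$. The edges $\circ_v\bullet_v$, $\circ_v\bullet_{v+e_1}$ and $\circ_v\bullet_{v+e_2}$ are said to have type $0$, $1$ and $2$. Fix $\theta>0$ and a magnetic field $b=(b_1,b_2)\in\R^2$. The three types of edges receive the weights
\[
\gamma_v,\qquad e^{b_1},\qquad e^{b_2},
\]
where the $\gamma_v$ are i.i.d.\ with density $x^{\theta-1}e^{-x}/\Gamma(\theta)$. Large $\theta$ is weak disorder and small $\theta$ is strong disorder. A dimer configuration is sampled with probability proportional to the product of its weights. If it has $N_j$ edges of type $j$, then
\[
m=(N_1/L,\;N_2/L)\in\Z^2
\]
lists, up to order and sign, the height changes around the two cycles of the torus. Write $\langle\cdot\rangle_b$ for the average over dimer configurations and $\bar m_L(b)=\langle m\rangle_b$. The symbols $\P$, $\E$ and $\Var$ refer to the weights, and $\Var X=\E|X-\E X|^2$.

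Let $Z(Lb)$ be the partition function and let $\mu=\E\log\gamma_v$. The three configurations which use a single type of edge have free energies $\mu$, $b_1$ and $b_2$. We say that $b$ is \textbf{not frozen} if
\begin{equation}\label{notfrozen}
\liminf_{L\to\infty}L^{-2}\,\E\log Z(Lb)>\max(\mu,b_1,b_2).
\end{equation}
By Jensen's inequality and the classical solution of the model with constant weights, this holds whenever $e^\mu,e^{b_1},e^{b_2}$ satisfy the strict triangle inequalities. An example is $b=(\mu,\mu)$.

\begin{thm}\label{T:main}
Let $\theta>0$, and let $U$ be a bounded open set containing a field which is not frozen. There is $c>0$ such that for all large $L$,
\[
\int_U\Var\big(\bar m_L(b)\big)\,db\ \ge\ c\log L .
\]
\end{thm}

A stronger version for the first absolute moment is given in Theorem \ref{T:precise}. It also shows that the thermal variance of $m$ stays bounded on average, so that the divergence is due to the disorder.

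The theorem comes from an exact solution. The spectral curve of the model has genus $g=(L-1)(L-2)/2$, and it is determined by its boundary coefficients and by the areas of the $g$ holes of its amoeba. In Theorem \ref{T:law} we show that, given the boundary coefficients, the density of these areas is an explicit function of a single linear combination of the coefficients of the curve.

The solution also has consequences for the free energy. Let $T=\{s\in\R^2:s_1,s_2\ge0,\ s_1+s_2\le1\}$ be the triangle of slopes. For every periodic dimer model the surface tension satisfies $\det D^2\sigma=\pi^2$, except at finitely many conical points, which are the gaseous phases \cite{KOS}. Both features disappear here.

\begin{thm}\label{T:tension}
Let $p$ be any subsequential limit of $b\mapsto L^{-2}\E\log Z(Lb)$, and let $\sigma$ be its Legendre transform. On each compact subset of $\inte T$ there are $c,C>0$ such that, in the sense of Alexandrov,
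\[
\pi^2+c\ \le\ \det D^2\sigma\ \le\ C .
\]
In particular there is no gaseous phase.
\end{thm}

We do not prove the whole of the super-roughness prediction. Theorem \ref{T:main} is a lower bound, it is averaged over an arbitrarily small set of fields, and it uses the Gamma law. We expect $\log L$ to be the true order. The $\log^2L$ law for height differences is not proved here.

\subsection{Relation with previous work}

On the torus, the height change was shown to have a discrete Gaussian limit by Boutillier and de Tili\`ere \cite{BdT}, Dub\'edat \cite{Dub}, and Dub\'edat and Gheissari \cite{DG}. Basok \cite{Basok} treated higher genus and related the limit of \cite{BLR1,BLR2} to the compactified free field. Recent work has extended the Gaussian picture to further domains and weights \cite{BN,BGG,CD,Huang}. The methods of \cite{BLR16,BLR1} also cover some random environments of Temperleyan type. In all these results the topological part of the fluctuations, when there is one, is of order one.

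For dimers with independent weights, the evidence for super-roughness has come from the renormalisation group, from replica calculations and from simulations \cite{ZLH,BETZ,Perret}. The closest rigorous work is that of Duits and Van Peski \cite{DVP}. They introduced Gamma weights on the Aztec diamond, showed that the free energy has no phase transition, and found fluctuations of order $n^{2/3}$ at the turning points. Our model is a honeycomb analogue of theirs. It can also be viewed as a dense system of non-intersecting log-gamma polymers \cite{Sep}. Disorder which is constant along lines is studied in \cite{BPZ,MT}. The absence of gaseous phases in Theorem \ref{T:tension} is in the spirit of Aizenman and Wehr \cite{AW}. We know of no earlier proof of super-rough fluctuations in the bulk of a dimer model with i.i.d.\ weights.

We use the description of spectral curves by Kenyon, Okounkov and Sheffield \cite{KOS,KO}, and the integrable structure found by Goncharov and Kenyon \cite{GK}, in the form proved by George and Inchiostro \cite{GI}. The idea that a product of Gamma laws becomes explicit in the spectral variables of an integrable system has a one-dimensional precedent in tridiagonal matrix models and the Toda chain \cite{DE,Spohn}. Our last step adapts the lower bound of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}, with the proof by Lipschitz truncation of Ambrosio, Stra and Trevisan \cite{AST}.

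\subsection{Overview of the proof and organisation of the paper}

The proof has three steps.
\begin{enumerate}
\item The areas $a_k$ of the holes, indexed by the lattice points $k$ inside the triangle $LT$, are action variables of an integrable system. We show that the Gamma measure is a Gibbs measure for this system. This gives the density of $(a_k)$.
\item The logarithmic derivative of the density in $a_k$ is proportional to the value, on the $k$-th hole, of a positive harmonic function on the curve. This function varies slowly. Hence the areas in a typical window of side $L^{1/5}$ are close to i.i.d.\ exponential variables conditioned on their sum.
\item As the field varies, the mean height change essentially transports Lebesgue measure to the measure $\pi^2ds+\sum_ka_k\delta_k$. Two independent environments therefore give a coupling of two such measures. In two dimensions, any such coupling moves mass by a distance of order at least $\sqrt{\log L}$ on average.
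\end{enumerate}
Section \ref{S:setup} collects the results that we quote. Sections \ref{S:law}, \ref{S:local} and \ref{S:fluct} carry out the three steps. The matching estimate is proved in Appendix \ref{S:app}.

\section{Background and setup}\label{S:setup}

\subsection{Partition function and Ronkin function}

In this section $L\ge4$ and the edges of $G_L$ have arbitrary positive weights. Our model is the case of weights $(\gamma_v,1,1)$, with the field entering through the variable $B=Lb$.

Let $\Delta=LT$, and let $I$ be the set of the $g$ lattice points in its interior. Let $Z_m$ be the total weight of the configurations with height change $m\in\Delta\cap\Z^2$, and put
\[
Z(B)=\sum_mZ_me^{m\cdot B},\qquad P(z,w)=\sum_m(-1)^{m_1m_2}Z_mz^{m_1}w^{m_2}.
\]
Up to the signs of $z$ and $w$, the polynomial $P$ is the Kasteleyn determinant. Its \textbf{boundary coefficients} are the $Z_m$ with $m\in\partial\Delta$. We have $\bar m_L(b)=\nabla\log Z(Lb)$, and Kasteleyn's formula gives
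\begin{equation}\label{kast}
\max_{|z|=e^{B_1},\,|w|=e^{B_2}}|P(z,w)|\le Z(B)\le2\max_{\pm,\pm}|P(\pm e^{B_1},\pm e^{B_2})|.
\end{equation}

The \textbf{Ronkin function} $N(B)$ is the average of $\log|P|$ over the torus $|z|=e^{B_1}$, $|w|=e^{B_2}$. It is convex and its gradient lies in $\Delta$. By Jensen's formula, $N(B)\ge\log Z_v+v\cdot B$ for each of the three vertices $v$ of $\Delta$. Since $N(0)\ge N(B)-B\cdot\nabla N(B)$, we obtain
\begin{equation}\label{escape}
L\max(0,B_1,B_2)-B\cdot\nabla N(B)\le N(0)-\min_v\log Z_v .
\end{equation}

\subsection{Harnack curves}

The \textbf{spectral curve} $\mathcal C$ is the closure of $\{P=0\}$ in the projective plane. Its \textbf{amoeba} is the image of $\mathcal C\cap(\C^*)^2$ under $\Log(z,w)=(\log|z|,\log|w|)$. The curve is a Harnack curve \cite{KOS}, which has the following consequences.

\begin{prop}[\cite{KOS,KO,KO2,MR}]\label{P:harnack}
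\begin{enumerate}
\item[(i)] On each component of the complement of the amoeba, $\nabla N$ is a constant lattice point of $\Delta$. This point lies in $I$ exactly when the component is bounded. Let $a_k$ be the area of the component with gradient $k\in I$, with $a_k=0$ if there is none. The curve is smooth in $(\C^*)^2$ if and only if all $a_k>0$. In the interior of the amoeba, $\det D^2N=\pi^{-2}$.
\item[(ii)] Suppose that $\mathcal C$ is smooth. Its real part consists of $g+1$ circles: the circles $O_k$, $k\in I$, which $\Log$ maps onto the boundaries of the holes, and an outer circle $O_\partial$. They cut $\mathcal C$ into two conjugate halves. Let $S$ be one of these. Then $\Log$ is a diffeomorphism from $S$ onto the interior of the amoeba, and $s=\nabla N\circ\Log$ is a diffeomorphism from $S$ onto $\inte\Delta\setminus I$. It tends to $k$ at $O_k$ and to $\partial\Delta$ at $O_\partial$. For a fixed sign $\epsilon$,
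\begin{equation}\label{args}
\pi\,ds_1=\epsilon\,d\arg w,\qquad\pi\,ds_2=-\epsilon\,d\arg z .
\end{equation}
\end{enumerate}
\end{prop}

In particular, if all $a_k>0$ and $f$ is continuous with compact support in $\inte\Delta$, then
\begin{equation}\label{push}
\int_{\R^2}f(\nabla N(B))\,dB=\pi^2\int f(s)\,ds+\sum_{k\in I}a_kf(k).
\end{equation}

We use $s$ as a coordinate on $S$, and we set $M=\pi D^2N$. This matrix is positive definite with determinant $1$. By \eqref{args}, $s_1$ and $s_2$ are harmonic, and their conjugates are multiples of $\log|w|$ and $\log|z|$. Computing $ds_i\wedge*ds_j$ gives $M_{ij}\,ds$. Hence, for a smooth function $f(s)$,
\begin{equation}\label{metric}
df\wedge*df=\langle M\nabla f,\nabla f\rangle\,ds,\qquad d*df=\tr(MD^2f)\,ds .
\end{equation}

Call a function on $S$ \textbf{balanced} if, for each $k\in I$, it extends smoothly to $O_k$, is constant there, and has zero flux through $O_k$. The functions $s_1,s_2$ are balanced, because their conjugates are single-valued. So is every smooth function of $s\in\inte\Delta$. By Hopf's lemma, a balanced superharmonic function obeys the minimum principle on $\inte\Delta$, with each $O_k$ regarded as the interior point $k$.

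\subsection{The spectral transform}

Let $\cW$ be the space of edge weights modulo those gauge transformations which preserve the weight of every configuration. In logarithmic coordinates it is a vector space of dimension $L^2+2$.

The edges of any two types form $L$ disjoint cycles, called zig-zag cycles. A \textbf{leaf} is a subset of $\cW$ on which $Z_{(0,0)}$ and the $3L$ alternating products of weights along these cycles are fixed. Leaves are parallel affine subspaces of dimension $2g$, and so each carries a Lebesgue measure. The boundary coefficients are constant on a leaf. The roots of $P$ on the three coordinate lines are, up to sign, the alternating products or their inverses.

\begin{prop}\label{P:spectral}
\begin{enumerate}
\item[(i)] \cite{KO} The map sending $P$ to its boundary coefficients and its areas $a=(a_k)$ is a homeomorphism from the set of spectral polynomials onto $\mathcal B\times[0,\infty)^g$. Here $\mathcal B$ is the set of all possible boundary coefficients, multiple roots being allowed.
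\item[(ii)] \cite{KO} On a generic leaf, the weights with smooth spectral curve form a set of full measure. The spectral transform, which is birational, maps this set bijectively onto the set of pairs consisting of a vector $a\in(0,\infty)^g$ and points $(z_k,w_k)\in O_k$, $k\in I$, on the corresponding curve.
\item[(iii)] \cite{GK,GI} On a generic leaf, the spectral transform takes the Goncharov--Kenyon symplectic form, which has constant coefficients in logarithmic coordinates, to a constant multiple of $\sum_kd\log z_k\wedge d\log w_k$.
\end{enumerate}
\end{prop}

Part (iii) is the theorem of George and Inchiostro that, for the triangle $\Delta$, the spectral transform identifies the dimer integrable system with Beauville's. We only use its consequence that Lebesgue measure on the leaf is a constant multiple of $|\bigwedge_kd\log|z_k|\wedge d\log|w_k||$.

\section{Law of the spectral curve}\label{S:law}

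\subsection{Hole areas and Lebesgue measure}

Let $\mathcal C$ be smooth, and vary $P$ by a real polynomial $\delta P$ supported on $I$. The forms
\begin{equation}\label{omega}
\omega=\frac{\delta P\,dz}{zw\,\partial_wP}=-\,\delta(\log w)\;d\log z
\end{equation}
are the real holomorphic differentials of $\mathcal C$. In the last expression $w$ is varied at fixed $z$. It remains valid with $z/w$ in place of $z$, since this substitution preserves $d\log z\wedge d\log w$. The variation of the area of a hole is
\[
\delta a_k=\pm\oint_{O_k}\omega .
\]
A holomorphic differential whose periods on all the $O_k$ vanish is zero. With Proposition \ref{P:spectral}(i) and invariance of domain, this shows that for fixed boundary coefficients the $a_k$ are smooth coordinates. We write $\omega_l$ for the differential attached to $\partial/\partial a_l$, so that $\oint_{O_k}\omega_l=\pm1_{k=l}$.

\begin{lemma}\label{L:lebesgue}
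On every leaf, the image of Lebesgue measure under the map $a$ is a constant multiple of Lebesgue measure on $[0,\infty)^g$.
\end{lemma}

\begin{proof}
First take a generic leaf. Parametrise $O_k$ by $t_k\in\R/\Z$, smoothly in $a$. By \eqref{omega},
\[
d\log|z_k|\wedge d\log|w_k|=\sum_l\omega_l(\partial_{t_k})\,da_l\wedge dt_k+(\text{terms in }da\wedge da).
\]
The exterior product over $k$ must contain every $dt_k$. It therefore equals $\pm\det\big(\omega_l(\partial_{t_k})\big)_{k,l}\,da\,dt$.

This determinant never vanishes. Otherwise a nonzero real holomorphic differential would have a zero on each $O_k$. It has an even number of zeros on each such circle, so it would have at least $2g>2g-2$ zeros. Thus the determinant has constant sign, and the integral over $t$ of its absolute value is $|\det(\oint_{O_k}\omega_l)|=1$. Proposition \ref{P:spectral} gives the claim.

To pass to an arbitrary leaf, we check that the map from $\cW$ to $P$ is proper over compact sets of boundary coefficients. If $P$ stays bounded, the log-weights of all configurations are bounded above. Under the uniform law on configurations every edge has probability $1/3$, by symmetry. So the average of these log-weights is the average of the three numbers $\log Z_v$, and it is bounded. Hence all the log-weights are bounded. They are linear forms which separate the points of $\cW$, because the configurations span the affine space of unit flows. This proves properness.

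With Proposition \ref{P:spectral}(i), it follows that for continuous compactly supported $f$, the integral of $f(a)$ over a leaf is finite and depends continuously on the leaf. Generic leaves are dense, and the lemma follows.
\end{proof}

\subsection{Gamma weights}

From now on the weights are $(\gamma_v,1,1)$. For $d\in\Z/L\Z$ put $S_d=\sum_{v_1+v_2=d}\gamma_v$, and define
\[
H=\sum_{m_1+m_2=L-1}Z_m .
\]

\begin{lemma}\label{L:H}
We have $Z_{(i,L-i)}=\binom Li$ and $H=\prod_dS_d$.
\end{lemma}

\begin{proof}
The $d$-th zig-zag cycle of edges of types $1$ and $2$ contains the vertices $\circ_v$ with $v_1+v_2=d$ and the vertices $\bullet_v$ with $v_1+v_2=d+1$. Each cycle must lose as many white as black vertices to edges of type $0$. So every antidiagonal carries the same number of these edges, namely $L-m_1-m_2$.

If this number is $0$, each cycle is covered by edges of type $1$ only or by edges of type $2$ only. If it is $1$, any choice of one edge on each antidiagonal removes one white and one black vertex from each cycle, and then there is exactly one completion.
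\end{proof}

Let $\mathcal R$ be the list of the products of the $\gamma_v$ along the $L$ rows and the $L$ columns. It determines the leaf. By Proposition \ref{P:spectral}(i), $H$ is a function of $\mathcal R$ and $a$. Define
\[
F(y)=\int_{x_1+\dots+x_L=0}\exp\Big(-\sum_de^{x_d+y/L}\Big)\,dx,\qquad\kappa=-\frac{F'}F(\log H)>0 .
\]

\begin{thm}\label{T:law}
Given $\mathcal R$, the vector of hole areas has a density on $(0,\infty)^g$ which is proportional to $F(\log H)$. Moreover $\E\kappa^4\le CL^4$, with $C$ depending only on $\theta$.
\end{thm}

\begin{proof}
Given $\mathcal R$, the vector $(\log\gamma_v)$ lies in an affine space of dimension $(L-1)^2$. The product of all the $\gamma_v$ is fixed there, so the density is proportional to $\exp(-\sum_dS_d)$.

A gauge transformation which preserves the unit weights multiplies the $\gamma_v$ on the $d$-th antidiagonal by $e^{x_d}$, where $\sum x_d=0$, and all such $x$ occur. These transformations preserve $\mathcal R$. The quotient by them has dimension $(L-1)^2-(L-1)=2g$, so it is the whole leaf. Integrating $\exp(-\sum e^{x_d}S_d)$ over $x$ gives $F(\sum\log S_d)=F(\log H)$. This is the density on the leaf, and Lemma \ref{L:lebesgue} gives the first claim.

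Differentiating $F$ shows that $\kappa$ is the conditional expectation of $L^{-1}\sum_v\gamma_v$ given the point of $\cW$. The second claim follows by Jensen's inequality.
\end{proof}

\subsection{The derivative of the density}

Fix $\mathcal R$ with distinct row products and distinct column products, as is almost surely the case, and let $a\in(0,\infty)^g$. The curve then meets the lines $z=0$ and $w=0$ transversally. To study the line at infinity, put $\xi=1-(-1)^Lz/w$ and $t=1/w$. By Lemma \ref{L:H} and the definition of $H$,
\[
w^{-L}P=\xi^L+t\,(H+O(\xi))+O(t^2).
\]
So $\mathcal C$ has a single point $x_\infty\in O_\partial$ at infinity and is smooth there. The function $\xi$ is a local coordinate at $x_\infty$, and
\begin{equation}\label{infty}
w=-H\xi^{-L}(1+O(\xi)).
\end{equation}
In particular Proposition \ref{P:harnack}(ii) applies.

Let $\ell=L-s_1-s_2$, a positive harmonic function on $S$. By \eqref{escape} it tends to $0$ at $x_\infty$. By \eqref{args} we can therefore choose the sign in the local coordinate $u=\pm\log(1-\xi)$ so that
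\begin{equation}\label{ell}
\pi\ell=\im u\qquad\text{near }x_\infty .
\end{equation}

Consider the meromorphic differential on $\mathcal C$ whose only pole is $du/u^2$ at $x_\infty$ and whose periods on the $O_k$ vanish. It is real, by uniqueness. It has a single-valued primitive $\Phi=-1/u+O(1)$ on $S$, which we normalise to be real on $O_\partial\setminus\{x_\infty\}$. The function
\[
\phi=\im\Phi
\]
is harmonic and balanced. It vanishes on $O_\partial\setminus\{x_\infty\}$ and has the singularity of a Poisson kernel at $x_\infty$. It is positive by the minimum principle. We regard $\phi$ as a continuous function on $\inte\Delta$, so that $\phi(k)$ is its value on $O_k$.

\begin{prop}\label{P:beta}
Let $\beta_k=-\partial_{a_k}\log F(\log H)$. Then $\beta_k=\kappa\,\phi(k)/\pi$. Moreover, for $0<t\le\infty$,
\begin{equation}\label{stein}
\P(a_k\le t)=\E\big[\beta_k\min(a_k,t)\big].
\end{equation}
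\end{prop}

\begin{proof}
Use \eqref{omega} at fixed $z/w$, together with \eqref{infty}. This gives $(\omega_k/du)(x_\infty)=\pm\partial_{a_k}\log H$.

Apply Cauchy's theorem to $\Phi\omega_k$ on $S$ with a small half-disc at $x_\infty$ removed, and take imaginary parts. The form $\omega_k$ is real along the boundary circles. So $O_\partial$ contributes $0$, and $O_l$ contributes $\phi(l)\oint_{O_l}\omega_k$. The half-circle contributes $\pm\pi(\omega_k/du)(x_\infty)$ in the limit. Hence
\[
|\partial_{a_k}\log H|=\phi(k)/\pi>0 .
\]
Thus $\beta_k$ has constant sign on the orthant. It is positive, because the density is integrable.

Conditionally on $\mathcal R$ and on the other areas, $a_k$ has a decreasing density $q$ with $q'=-\beta_kq$. By Tonelli's theorem, $\int\min(x,t)(-q'(x))\,dx=\int_0^tq$, which is \eqref{stein}.
\end{proof}

\section{Local independence of the hole areas}\label{S:local}

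Fix an open square $Q$, with sides parallel to the axes, such that the closure of the concentric square $4Q$ lies in $\inte T$. Write $Q_r=L\cdot(rQ)\subset\Delta$. In this section the constants depend only on $\theta$ and $Q$, and $L$ is large. Put
\[
A=1+L^{-2}\sum_v|\log\gamma_v| .
\]
For each fixed $r$, the moments $\E e^{rA}$ are bounded as $L\to\infty$, because $|\log\gamma_v|$ has an exponential moment.

Let $K=\lfloor L^{1/5}\rfloor$. A \textbf{window} is an open square of side $K$ with vertices in $(\Z+\frac12)^2$. It contains $K^2$ lattice points. We fix $n\ge cL^2/K^2$ disjoint windows in $Q_1$, and sums over $W$ refer to this family.

\subsection{Some a priori estimates}

\begin{lemma}\label{L:apriori}
If $\nabla N(B)\in Q_4$, then $|B|\le CAL$. Moreover
\[
\sum_{k\in Q_4}a_k\le CA^2L^2,\qquad\int_{Q_4}\tr M\,ds\le CAL^2 .
\]
\end{lemma}

\begin{proof}
There are at most $3^{L^2}$ configurations, so the right side of \eqref{escape} is at most $3AL^2$. When $\nabla N(B)\in Q_4$, the left side is at least $cL|B|$. This proves the first claim, and the second follows because the holes are disjoint.

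For the third, $\tr M\,ds=\pi^{-1}\tr D^2N\,dB$. The integral of $\partial_i^2N$ along any line in direction $i$ is at most $L$, and we integrate over a square of side $CAL$.
\end{proof}

\begin{lemma}\label{L:mass}
We have $\int_{Q_2}\phi\,ds\le CL$.
\end{lemma}

\begin{proof}
Let $h(s)=(s_1^{-1}+s_2^{-1}+\ell^{-1})^{-1}$. This function is concave on $\Delta$, vanishes on $\partial\Delta$ and is at most $\ell$. Its Hessian is negative definite in the interior, so by scaling $-D^2h\ge c/L$ on $Q_2$. Since $\tr M\ge2$, formula \eqref{metric} shows that $h$ is superharmonic on $S$, with $-d*dh\ge(c/L)\,ds$ on $Q_2$.

Let $\chi$ be smooth, with $0\le\chi\le1$ and compact support in $Q_2\setminus I$. Let $V$ be the balanced function which vanishes on $O_\partial$ and solves $-d*dV=\chi\,ds$. It is obtained by minimising the energy among functions which vanish on $O_\partial$ and are constant on each $O_k$. The minimum principle gives $V\le CLh\le CL\ell$. By \eqref{ell}, the inward normal derivative of $V$ at $x_\infty$, in the coordinate $u$, is at most $CL$.

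Now apply Green's formula to $V$ and $\phi$. The circles $O_k$ contribute nothing, because both functions are balanced. So $\int\phi\chi\,ds$ equals $\pi$ times this normal derivative. Let $\chi$ increase to $1$ on $Q_2\setminus I$.
\end{proof}

\begin{lemma}\label{L:osc}
We have
\[
\sup_{Q_2}\phi\le e^{CA}\inf_{Q_2}\phi,\qquad\sup_{Q_2}\phi\le\frac{e^{CA}}L,\qquad\sum_W\osc_W\phi\le\frac{e^{CA}}K .
\]
\end{lemma}

\begin{proof}
Let $\chi(s)$ be smooth, equal to $1$ on $Q_3$ and supported in $Q_4$, with $|\nabla\chi|\le C/L$. The function $\chi^2/\phi$ is constant on each $O_k$ and vanishes near $O_\partial$. Since $\phi$ is harmonic and balanced, $\int\langle M\nabla\phi,\nabla(\chi^2/\phi)\rangle\,ds=0$. By Cauchy--Schwarz and Lemma \ref{L:apriori},
\[
\int_{Q_3}\langle M\nabla\log\phi,\nabla\log\phi\rangle\,ds\le4\int\langle M\nabla\chi,\nabla\chi\rangle\,ds\le CA .
\]
As $\det M=1$, we have $|x|^2\le\tr M\,\langle Mx,x\rangle$ for every vector $x$. A second application of Cauchy--Schwarz gives
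\begin{equation}\label{W11}
\int_{Q_3}|\nabla\log\phi|\,ds\le CAL .
\end{equation}

By the maximum and minimum principles, the oscillation of $\log\phi$ in a square is at most its oscillation on any surrounding contour. If the contour avoids the lattice points, this is at most the integral of $|\nabla\log\phi|$ along it. Averaging over the concentric square contours between $Q_2$ and $Q_3$ gives $\osc_{Q_2}\log\phi\le CA$. This is the first bound, and the second follows from Lemma \ref{L:mass}.

Combining the second bound with \eqref{W11} gives $\int_{Q_2}|\nabla\phi|\,ds\le e^{CA}$, for a larger $C$. The same contour argument gives $\osc_W\phi\le(C/K)\int_{2W}|\nabla\phi|\,ds$. The squares $2W$ lie in $Q_2$ and have bounded overlap, so the third bound follows.
\end{proof}

We now combine Lemma \ref{L:osc} with Proposition \ref{P:beta} and the moment bounds on $\kappa$ and $A$. Write $\osc_W\beta$ for the oscillation of $\beta_k$ over the lattice points of $W$.

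\begin{corollary}\label{C:beta}
We have
\[
\E\max_{k\in Q_2}\beta_k^4\,\le C,\qquad\frac1n\sum_W\E\osc_W\beta\le\frac{CK}L,
\]
and $\P(a_k\le t)\le Ct$ for all $k\in Q_2$ and $t>0$.
\end{corollary}

\begin{proof}
Jensen's inequality, as in the proof of Theorem \ref{T:law}, bounds every moment of $\kappa/L$. The first two claims then follow from Cauchy--Schwarz, and the last one from \eqref{stein}.
\end{proof}

\subsection{Comparison with the uniform law}

Let $X_W=\sum_{k\in W}a_k$. Let $\cF_W$ be generated by $\mathcal R$, by $X_W$ and by the areas outside $W$. Given $\cF_W$, the vector $(a_k)_{k\in W}$ lies in a simplex. Let $q_W$ be its density with respect to the uniform probability measure on this simplex, and let $D_W=\int|q_W-1|$. The uniform measure is the law of i.i.d.\ exponential variables conditioned on their sum.

\begin{prop}\label{P:local}
For $0<\eps<1$ let $\mathcal G_W=\{\eps K^2\le X_W\le K^2/\eps\}$. Then
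\[
\frac1n\sum_W\P(\mathcal G_W^c)\le C\eps,\qquad\frac1n\sum_W\E[D_W;\mathcal G_W]\le\frac{CK^4}{\eps L}.
\]
\end{prop}

\begin{proof}
Lemma \ref{L:apriori} and Markov's inequality bound the average probability that $X_W>K^2/\eps$. If $X_W<\eps K^2$, then at least half of the areas in $W$ are at most $2\eps$. By Corollary \ref{C:beta} and Markov's inequality, this has probability at most $C\eps$.

The gradient of $\log q_W$ along the simplex is the projection of $-(\beta_k)_{k\in W}$ onto the vectors of sum zero. Its length is at most $K\osc_W\beta$. On a convex domain of diameter $d$, in any dimension, the $L^1$ Poincar\'e inequality $\int|q-\bar q|\le\frac d2\int|\nabla q|$ holds, where $\bar q$ is the mean of $q$ \cite{AD}. Here $d=\sqrt2X_W$, so
\[
D_W\le KX_W\,\E[\osc_W\beta\mid\cF_W].
\]
The second claim follows from Corollary \ref{C:beta}.
\end{proof}

For a vector $x$ indexed by the lattice points of $W$, define
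\[
\|x\|_W=\sup\Big\{\sum_{k\in W}f(k)x_k:\ f\text{ is $1$-Lipschitz on $\R^2$ and vanishes outside }W\Big\}.
\]
Note that $\|x\|_W\le\frac K2\sum|x_k|$. The following estimate is proved in Appendix \ref{S:app}.

\begin{lemma}\label{L:AKT}
Let $x,x'$ be independent and uniform on the simplex $\{x_k\ge0,\ \sum_{k\in W}x_k=1\}$. For large $K$ we have $\E\|x-x'\|_W\ge c_0\sqrt{\log K}$, where $c_0>0$ is an absolute constant.
\end{lemma}

\begin{corollary}\label{C:far}
If $a$ and $a'$ are the hole areas in two independent environments, then
\[
\E\sum_W\|a-a'\|_W\ge cL^2\sqrt{\log L}.
\]
\end{corollary}

\begin{proof}
Let $\tilde a$ be a conditionally independent copy of $a$ given $\cF_W$, chosen so that $(a,\tilde a)$ is independent of $a'$. By the triangle inequality, $\E\|a-\tilde a\|_W\le2\,\E\|a-a'\|_W$.

We have $\|a-\tilde a\|_W\le KX_W$, and the conditional density of the pair $(a,\tilde a)$ in $W$ differs from $1$ by at most $2D_W$ in $L^1$. So Lemma \ref{L:AKT} gives
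\[
\E\big[\|a-\tilde a\|_W\mid\cF_W\big]\ge X_W\big(c_0\sqrt{\log K}-2KD_W\big).
\]
Fix $\eps$ so that the first bound of Proposition \ref{P:local} is at most $1/2$. Restrict to $\mathcal G_W$ and sum over $W$. This gives
\[
\sum_W\E\|a-\tilde a\|_W\ge nK^2\Big(\frac{c_0\eps}2\sqrt{\log K}-\frac{CK^5}{\eps^2L}\Big).
\]
Since $K^5\le L$, the claim follows.
\end{proof}

\section{Fluctuations of the height change}\label{S:fluct}

\subsection{Precise statement of the result}

\begin{thm}\label{T:precise}
Let $\theta$ and $U$ be as in Theorem \ref{T:main}. Then
\[
\liminf_{L\to\infty}\frac1{\sqrt{\log L}}\int_U\E\big|\bar m_L(b)-\E\bar m_L(b)\big|\,db>0 .
\]
On the other hand, $\int_U\langle|m-\bar m_L(b)|^2\rangle_b\,db\le2\diam U$ for all $L$ and all weights.
\end{thm}

Theorem \ref{T:main} follows from the first statement by Cauchy--Schwarz. The second statement is elementary. The integrand is the Laplacian of $\log Z$ at $B=Lb$, and $\partial_i^2\log Z$ has integral at most $L$ along any line in direction $i$.

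\subsection{From the Ronkin function to the height change}

\begin{lemma}\label{L:ronkin}
Let $D=\log Z-N$. Then $0\le D\le(2L+1)\log2$. For each $R$ there is a constant $C_R$, independent of $L$ and of the weights, such that
\[
\int_{[-R,R]^2}\big|\bar m_L(b)-\nabla N(Lb)\big|\,db\le C_R .
\]
\end{lemma}

\begin{proof}
By \eqref{kast}, $D\ge0$. Let $f$ be a polynomial of degree $L$ with roots $z_i$. On the circle $|z|=e^x$, the function $\log|f|$ exceeds its average by at most
\[
\sum_i\log\big(1+e^{-|x-\log|z_i||}\big).
\]
This sum is at most $L\log2$, and its integral over $x\in\R$ is at most $2L$. Apply this to $P(\cdot,\pm e^{B_2})$, and then to $P(z,\cdot)$ for each $z$ with $|z|=e^{B_1}$. With \eqref{kast}, we get the upper bound on $D$, and we find that the integral of $D$ over $[-RL-1,RL+1]^2$ is at most $C_RL^2$.

Both $\log Z$ and $N$ are convex. Comparing derivatives with difference quotients, and using $D\ge0$, gives for almost every $B$
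\[
|\partial_i\log Z-\partial_iN|(B)\le D(B+e_i)+D(B-e_i)+\partial_iN(B+e_i)-\partial_iN(B-e_i).
\]
The last difference has integral at most $2L$ along any line in direction $i$. Integrate over $[-RL,RL]^2$ and divide by $L^2$.
\end{proof}

\subsection{The surface tension}

The functions $b\mapsto L^{-2}\E\log Z(Lb)$ are convex, have gradients in $T$ and are bounded at $0$. So every sequence of values of $L$ has a subsequence along which they converge locally uniformly, to a convex function $p$. We work along such a subsequence. Put $p_L(b)=L^{-2}N(Lb)$.

Changing one $\log\gamma_v$ by $x$ changes $\log Z$ by at most $|x|$. Hence $\Var\log Z(B)\le CL^2$ by the Efron--Stein inequality. Using Lemma \ref{L:ronkin} and a finite net, we get, for fixed $R$ and $\delta>0$ and for large $L$,
\begin{equation}\label{conc}
\P\Big(\sup_{|b|\le R}|p_L(b)-p(b)|>\delta\Big)\le C_{R,\delta}\,L^{-2}.
\end{equation}

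Let $\nu$ be the image of Lebesgue measure under $\nabla p$, restricted to $\inte T$. This is the Monge--Amp\`ere measure of $\sigma$.

\begin{proof}[Proof of Theorem \ref{T:tension}]
It suffices to bound $\nu$ on a square $Q$ as in Section \ref{S:local}. Let $f\ge0$ be continuous, nonzero and supported in $Q$. By \eqref{push},
\begin{equation}\label{nuL}
\int f(\nabla p_L)\,db=\pi^2\int f\,ds+L^{-2}\sum_ka_kf(k/L).
\end{equation}
By \eqref{conc} and convexity, $\nabla p_L\to\nabla p$ locally in measure. By Lemma \ref{L:apriori}, the integrand on the left vanishes for $|b|>CA$. So \eqref{nuL} converges in probability to the constant $\int f\,d\nu$.

For the lower bound, use $\P(a_k\le t)\le Ct$ and Markov's inequality. For a small $t$ independent of $f$, the last term of \eqref{nuL} is at least $\frac t4\int f\,ds$ with probability at least $1/2$. Hence $\nu\ge(\pi^2+t/4)\,ds$ on $Q$.

For the upper bound, let $\beta_-=\min_{k\in Q_2}\beta_k$. By \eqref{stein}, $\E[\beta_ka_k]=1$. Sum this over $k\in Q_2$ and use Lemmas \ref{L:apriori} and \ref{L:osc}. We obtain $\E[e^{CA}\beta_-]\ge c$. The variable $e^{CA}\beta_-$ has a bounded second moment, by Corollary \ref{C:beta}, and $A$ is tight. By the Paley--Zygmund inequality there is $c'>0$ such that the event $\mathcal E=\{\beta_-\ge c'\}$ has probability at least $c'$. Since $\E[a_k;\mathcal E]\le1/c'$, the conditional expectation of \eqref{nuL} given $\mathcal E$ is at most $C\int f\,ds+o(1)$. Hence $\nu\le C\,ds$ on $Q$.
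\end{proof}

\begin{lemma}\label{L:interior}
If $p(b)>\max(\mu,b_1,b_2)$, then every subgradient of $p$ at $b$ lies in $\inte T$.
\end{lemma}

\begin{proof}
Suppose that a subgradient lies on the side of $T$ on which the edges of type $j$ have density zero. Multiply the weights of type $j$ by $e^{-t}$, where $t>0$, and let $Z_t$ be the resulting partition function. This amounts to changing the field, and to multiplying by a constant if $j=0$. The subgradient inequality gives $\lim L^{-2}\E\log Z_t\ge p(b)$.

Fix $\alpha\in(0,1)$ and put $\lambda_\alpha=\max(\alpha^{-1}\log\E\gamma_v^\alpha,b_1,b_2)$. A configuration is determined by its edges of type $j$ up to at most $2^L$ choices, one binary choice for each zig-zag cycle of the other two types. Since $x\mapsto x^\alpha$ is subadditive,
\[
\E Z_t^\alpha\le e^{\alpha\lambda_\alpha L^2}\,2^L\,(1+e^{-\alpha t})^{L^2}.
\]
By Jensen's inequality, $p(b)\le\lambda_\alpha+\alpha^{-1}\log(1+e^{-\alpha t})$. Letting $t\to\infty$ and then $\alpha\to0$ gives $p(b)\le\max(\mu,b_1,b_2)$.
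\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T:precise}]
It is enough to show that the lower limit is positive along any subsequence on which the free energy converges, say to $p$.

\emph{Choice of the square.} By \eqref{notfrozen}, the open set $U'=\{b\in U:p(b)>\max(\mu,b_1,b_2)\}$ is nonempty. By Lemma \ref{L:interior} and Theorem \ref{T:tension}, the image under $\nabla p$ of Lebesgue measure on $U'$ is an absolutely continuous measure on $\inte T$. The convex function $\sigma$ is differentiable almost everywhere on $T$. So there is $b^*\in U'$ such that $s^*=\nabla p(b^*)$ lies in $\inte T$ and $\sigma$ is differentiable at $s^*$. Then $b^*$ is the unique minimiser of $p(b)-b\cdot s^*$.

Take a closed disc in $U$ centred at $b^*$. On its boundary, $p(b)-b\cdot s^*$ exceeds its minimum by a positive amount. Choose a small square $Q$ centred at $s^*$, as in Section \ref{S:local}. By \eqref{conc}, with probability at least $1-CL^{-2}$ the following holds for all $s\in Q$: the function $p_L(b)-b\cdot s$ is larger on the boundary of the disc than at $b^*$. By convexity its minimisers then lie in the disc. In other words,
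\begin{equation}\label{inU}
\nabla N(B)\in Q_1\quad\Longrightarrow\quad B\in LU .
\end{equation}

\emph{The coupling.} Take two independent environments, and mark the second with a prime. Let $\mathcal A$ be the event that \eqref{inU} holds for both. For each window choose a function which attains $\|a-a'\|_W$, and let $f$ be the sum of these functions. Then $f$ is $1$-Lipschitz and vanishes outside $Q_1$. By \eqref{push}, on $\mathcal A$ we have
\[
\sum_W\|a-a'\|_W=\int_{\R^2}\big(f(\nabla N)-f(\nabla N')\big)\,dB\le L^2\int_U|\nabla N(Lb)-\nabla N'(Lb)|\,db .
\]
By Lemma \ref{L:apriori}, the left side is always at most $CKL^2(A^2+A'^2)$. By Cauchy--Schwarz, its expectation on $\mathcal A^c$ is $O(KL)=o(L^2)$. Corollary \ref{C:far} now gives
\[
\E\int_U|\nabla N(Lb)-\nabla N'(Lb)|\,db\ge c\sqrt{\log L}.
\]
By Lemma \ref{L:ronkin}, we may replace $\nabla N(Lb)$ and $\nabla N'(Lb)$ by $\bar m_L(b)$ and $\bar m_L'(b)$ at the cost of a bounded error. Finally, $\E|\bar m_L-\bar m_L'|\le2\,\E|\bar m_L-\E\bar m_L|$. This completes the proof.
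\end{proof}

\appendix
\section{A matching lower bound}\label{S:app}

We prove Lemma \ref{L:AKT} by the method of \cite{AST}. All constants in this appendix are absolute.

Let $e,e'$ be independent vectors of i.i.d.\ standard exponential variables, indexed by the lattice points of $W$, and let $\Sigma,\Sigma'$ be their sums. We may take $x=e/\Sigma$ and $x'=e'/\Sigma'$, and these vectors are independent of the sums. Since $e-e'=\Sigma(x-x')+(\Sigma-\Sigma')x'$ and $\|x'\|_W\le K$,
\[
\E\|e-e'\|_W\le K^2\,\E\|x-x'\|_W+\sqrt2K^2 .
\]
It therefore suffices to show that $y=e-e'$ satisfies $\E\|y\|_W\ge cK^2\sqrt{\log K}$.

Let $W'$ be the square concentric with $W$ of side $K-\frac12$. Let $\eta$ be a smooth radial probability density supported in the disc of radius $1/4$, and put $\rho=\sum_ky_k\,\eta(\cdot-k)$. Let $u$ be the solution of the Poisson equation $-\nabla^2u=\rho$ in $W'$ with zero boundary values.

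The Green function $G$ of $W'$ satisfies $|\nabla_zG(z,z')|\le C/|z-z'|$, as in any convex domain \cite{Fromm}. Hence $\nabla u(z)=\sum_ky_kv_k(z)$, with deterministic vectors satisfying $\sum_k|v_k(z)|^2\le C\log K$. Also $G(z,z')\ge c\log K$ when $z,z'$ are within distance $1$ of each other in the central half of $W'$. The $y_k$ are independent and centred, with finite fourth moment. It follows that
\begin{equation}\label{moments}
\E\int|\nabla u|^2\ge cK^2\log K,\qquad\E J\le CK^2\log^2K,\qquad\text{where }J=\int|\nabla u|^4 .
\end{equation}

We use Lipschitz truncation with zero boundary values \cite{DMS}, whose constants on a square do not depend on its size. For each $\lambda>0$ it provides a $C\lambda$-Lipschitz function $f$, vanishing outside $W'$, such that the set $E=\{f\ne u\}$ has area at most $C\lambda^{-4}J$. Almost everywhere outside $E$ we have $\nabla f=\nabla u$. By H\"older's inequality,
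\[
\int f\rho=\int\nabla f\cdot\nabla u\ge\int|\nabla u|^2-\int_E\big(|\nabla u|^2+C\lambda|\nabla u|\big)\ge\int|\nabla u|^2-C\lambda^{-2}J .
\]
On the other hand, $f*\eta$ is $C\lambda$-Lipschitz and vanishes outside $W$. So
\[
\int f\rho=\sum_ky_k\,(f*\eta)(k)\le C\lambda\|y\|_W .
\]
Take expectations and use \eqref{moments}, with $\lambda=C_1\sqrt{\log K}$ for a large constant $C_1$. This gives $\E\|y\|_W\ge cK^2\sqrt{\log K}$, as required.\qed

\end{document}
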